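\documentclass[12pt]{amsart}
\usepackage{a4wide,amsthm,amsmath,amsfonts,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[$\beta$-expansions in higher dimensions]{Approximation properties of $\beta$-expansions in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
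Let $D\subset\R^d$ be a set of $m\geq2$ digits, and let $A$ be a contracting matrix with $m|\det A|>1$. We study how well the points of the associated self-affine set are approximated by the level $n$ sums $\sum_{i=1}^nA^iX_i$, where $X_i\in D$. We prove that for almost every $A$ the analogue of Khintchine's theorem holds for all approximating functions at once. No monotonicity, transversality or further restriction on the norm of $A$ is needed.

The same zero-full law holds for arbitrary families of shrinking boxes aligned with the eigenspaces of $A$. For simultaneous expansions in almost every tuple of bases with $\beta_1\cdots\beta_d<2$, this gives a weighted Khintchine theorem and an analogue of Gallagher's theorem on multiplicative approximation.

When there are two digits we also determine the local statistics: in every dimension, and for almost every $A$, the level $n$ sums converge at the scale of their mean spacing to a Poisson process.
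\end{abstract}

\maketitle

\section{Introduction}

The metric theory of Diophantine approximation in $\R^d$ rests on two zero-full laws. Let $\psi$ be non-increasing and let $\|\cdot\|$ denote distance to $\Z$. Khintchine \cite{Khi} showed that $\max_j\|qx_j\|<\psi(q)$ has infinitely many solutions for almost no or almost every $x$, according as $\sum\psi(q)^d$ converges or diverges. Gallagher \cite{Gal} proved the corresponding statement for $\prod_j\|qx_j\|<\psi(q)$, where the series is $\sum\psi(q)(\log q)^{d-1}$. In this article we prove analogues of both theorems for expansions in non-integer bases. Throughout, ``almost every'' refers to Lebesgue measure, which we denote by $\Leb$ or $|\cdot|$.

\subsection{Expansions in non-integer and matrix bases}
Let $D\subset\R^d$ have $m\geq2$ elements, and let $A$ be a real $d\times d$ matrix of spectral radius less than $1$. The \emph{level $n$ sum} of a word $X\in D^n$ is
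$$S(X):=\sum_{i=1}^nA^iX_i.$$
We write $\Sigma_n$ for the set of level $n$ sums, and $\mu_n$ for the law of $S(X)$ when $X$ is uniformly distributed. The infinite sums form a self-affine set $K$, which supports the limit $\mu$ of the measures $\mu_n$. We call $A$ \emph{supercritical} if $m|\det A|>1$. If $m|\det A|<1$ then $K$ is a null set. To $\Psi:\N\to\R_{\geq0}$ we associate
$$W(\Psi):=\bigcap_{k=1}^\infty\bigcup_{n=k}^\infty\big(\Sigma_n+[0,\Psi(n)]^d\big).$$
By the Borel--Cantelli lemma, $W(\Psi)$ is null when $\sum m^n\Psi(n)^d$ converges. Extending the terminology of Baker \cite{Bak1,Bak2}, we call $A$ \emph{approximation regular} if $W(\Psi)$ contains almost every point of $K$ whenever this series diverges. The case $d=1$, $D=\{0,1\}$, $A=1/\beta$ is that of $\beta$-expansions, for which Baker made the following conjecture.

\begin{conjecture}\label{conj}
The set of $\beta\in(1,2)$ that are not approximation regular is null.
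\end{conjecture}

The exceptional set is not allowed to depend on $\Psi$. Since $\Psi$ may be supported on a very sparse set, one has to control $\Sigma_n$ for \emph{every} large $n$, up to constant factors. Our main result does this in all dimensions and for all digit sets.

\begin{thm}\label{main}
Let $D\subset\R^d$ be finite with at least two elements. For almost every supercritical matrix $A$, the measure $\mu$ is equivalent to Lebesgue measure on $K$, and $A$ is approximation regular.
\end{thm}

When $d\geq2$ one can ask for different rates of approximation in different directions. Given bases $\beta_1,\ldots,\beta_d>1$, take $A=\mathrm{diag}(\beta_j^{-1})$ and $D=\{0,(1,\ldots,1)\}$. Then $K$ is the set of $x$ for which a single sequence of zeros and ones is a $\beta_j$-expansion of $x_j$ for every $j$.

\begin{thm}\label{simult}
For almost every $(\beta_1,\ldots,\beta_d)\in(1,2)^d$ with $\beta_1\cdots\beta_d<2$, the set $K$ has positive measure and the following statements hold.
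\begin{enumerate}
\item Let $\Psi_1,\ldots,\Psi_d:\N\to\R_{\geq0}$ tend to zero. The system
$$0\leq x_j-\sum_{i=1}^n\frac{\epsilon_i}{\beta_j^i}\leq\Psi_j(n)\qquad(1\leq j\leq d)$$
is satisfied by infinitely many binary words $(\epsilon_i)_{i=1}^n$ for almost no or almost every $x\in K$, according as $\sum2^n\Psi_1(n)\cdots\Psi_d(n)$ converges or diverges.
\item Let $\Psi:\N\to\R_{\geq0}$. The inequality
$$\prod_{j=1}^d\Big|x_j-\sum_{i=1}^n\frac{\epsilon_i}{\beta_j^i}\Big|\leq\Psi(n)$$
is satisfied by infinitely many binary words for almost no or almost every $x\in K$, according as $\sum2^nn^{d-1}\Psi(n)$ converges or diverges.
\end{enumerate}
\end{thm}

These theorems suggest that the level $n$ sums resemble independent random points. For two digits we prove that locally they do. We write $f$ for the density of $\mu$.

\begin{thm}\label{poisson}
Let $D=\{0,v\}$ with $v\in\R^d\setminus\{0\}$. For almost every supercritical $A$ the following holds. If $x$ is random with an absolutely continuous law, then the point process
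$$\big\{2^{n/d}(S(X)-x):X\in D^n\big\}$$
converges in distribution, jointly with $x$, to a process which given $x$ is Poisson with constant intensity $f(x)$.
\end{thm}

The proofs vary only the eigenvalues of $A$. Thus Theorems \ref{main} and \ref{poisson} also hold for almost every tuple of bases as in Theorem \ref{simult}, and for almost every complex base with $1<|\beta|<\sqrt2$ and digits $\{0,1\}$. The case $d=1$ contains Conjecture \ref{conj}. It also gives the exponential gap distribution conjectured by Benjamini and Solomyak \cite{BS}; see Remark \ref{gaps}.

In Section \ref{s2} we deduce Theorems \ref{main} and \ref{simult} from three properties of a typical parameter. The principal one says that two words with nearby sums agree in no more and no fewer places than two random words. This needs only estimates that are sharp in the exponent, and a Poincar\'e inequality turns it into information that is sharp up to constants. Section \ref{s3} contains our substitute for transversality, and in Section \ref{s4} we use it to verify the three properties. In Section \ref{s5} we show that they also imply Theorem \ref{poisson}.

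We first describe the closest earlier work. Baker \cite{Bak1} proved that Garsia numbers are approximation regular. In \cite{Bak2} he showed that if $\omega_n\to\infty$, then $W(\omega_n2^{-n})$ has full measure for almost every $\beta\in(1.497\ldots,2)$. This used the averaged pair correlation estimate of \cite{BS}. In \cite{Bak3} he reached functions such as $2^{-n}/n$ on the same interval. He also treated self-affine systems with generic translations and matrices of norm less than $1/2$, a setting pursued further with Koivusalo \cite{BK}. These results rely on transversality, and on conditions on $\Psi$ beyond divergence. Persson and Reeve \cite{PR} studied the Hausdorff dimension of closely related limsup sets. Note that the interval of transversality is of no help in Theorem \ref{simult} when $d\geq2$, because $1.497^2>2$.

Typical absolute continuity of $\mu$ is due to Solomyak \cite{Sol} for real bases, and to Shmerkin and Solomyak \cite{SS} for complex bases. See \cite{Sol2,Sol3} for results on Fourier decay and absolute continuity in higher dimensions. We prove what we need directly. Section \ref{s3} is related to the restricted projection theorem of Gan, Guo and Wang \cite{GGW} and to the tangency bounds of Zahl \cite{Zahl}. We need complex parameters and several parameters at once, and give an independent argument. It combines Wolff's hairbrush \cite{Wol}, C\'ordoba's $L^2$ method \cite{Cor}, and the summation of entropy over scales of Hochman and Shmerkin \cite{HS}. Separating tangent from transversal pairs, as in Section \ref{s4}, is an idea of Tsujii \cite{Tsu}, and the treatment of transversal pairs follows Peres and Schlag \cite{PS}. Section \ref{s5} is in the spirit of the Poisson rigidity theorem of Janvresse, Roy and de la Rue \cite{JRR}, although the proof is different.

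\section{Proof of Theorems \ref{main} and \ref{simult}}\label{s2}

\subsection{Normalisation to diagonal form}
Let $V=\K_1\times\cdots\times\K_r$, where each $\K_j$ is $\R$ or $\mathbb{C}$. Put $d_j=\dim_\R\K_j$ and $d=\sum d_j$. The role of $A$ is now played by coordinatewise multiplication by an element of
$$\Lambda:=\{\lambda\in V:\max_j|\lambda_j|<1,\ m\,\mathrm{Nm}(\lambda)>1\},\qquad\mathrm{Nm}(x):=\prod_j|x_j|^{d_j}.$$
We write $S_\lambda$ for $S$ when the parameter matters. For $t\in\R^r$ let
$$B(t):=\{x\in V:|x_j|\leq e^{-t_j}\text{ for all }j\},\qquad\la t\ra:=\sum_jd_jt_j.$$
From now on we assume that $D\subset V$ is \emph{non-degenerate}: no non-zero vector in its rational span has a zero coordinate. We fix two distinct digits and denote their difference by $v$.

\begin{prop}\label{typical}
Almost every $\lambda\in\Lambda$ has the following properties.
\begin{enumerate}
\item[(A)] The measure $\mu$ has a density $f\in L^1(V)$.
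\item[(B)] For every $\alpha>0$ there is $\gamma>0$ such that, for all large $n$,
$$\frac1n\sum_{i=1}^n\sin^2(\pi\,\xi\cdot\lambda^iv)\geq\gamma\qquad\text{whenever }e^{\alpha n}\leq|\xi|\leq m^{2n}.$$
\item[(C)] Let $\eta>0$, and let $\cD\supseteq D$ be a finite subset of the rational span of $D$. There is $\varepsilon>0$ such that the following holds for all but $o(m^n)$ words $X\in D^n$. If $Y\in\cD^n\setminus\{X\}$ has at most $\varepsilon n$ letters outside $D$, and $\mathrm{Nm}(S(Y)-S(X))\leq nm^{-n}$, then the proportion of $i$ with $X_i=Y_i$ is within $\eta$ of $1/m$.
\end{enumerate}
\end{prop}

This is proved in Section \ref{s4}. Here we prove the following theorem.

\begin{thm}\label{boxes}
Suppose $\lambda$ satisfies (A), (B) and (C). Then $\mu$ is equivalent to Lebesgue measure on $K$. Moreover, let $\mathcal{U}\subseteq\N^r$, and for $u\in\mathcal{U}$ let $n(u)\in\N$ and $b(u)\in V$. Assume that $\min_ju_j\to\infty$ and $b(u)\to0$ as $u$ runs through $\mathcal{U}$, and that
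$$\sum_{u\in\mathcal{U}}m^{n(u)}e^{-\la u\ra}=\infty.$$
Then almost every $x\in K$ lies in $\Sigma_{n(u)}+b(u)+B(u)$ for infinitely many $u$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{simult}]
Almost every matrix has distinct eigenvalues, and near such a matrix the eigenvalues and the (complex) eigenlines form a system of smooth coordinates. The rational span of $D$ is countable, so for almost every choice of eigenlines $D$ is non-degenerate in the diagonalising coordinates. Properties (A), (B) and (C) are Borel conditions. By Proposition \ref{typical} and Fubini's theorem they hold for almost every supercritical matrix.

For Theorem \ref{main} we may replace $\Psi(n)$ by $\min(\Psi(n),m^{-n/d})$. Each non-trivial cube $[0,\Psi(n)]^d$ contains a box $b+B(u)$ of comparable volume, with $u\in\N^r$ when $n$ is large. A given $u$ arises from finitely many $n$, and we keep only the largest. This changes the series by a bounded factor, so Theorem \ref{boxes} applies. The divergence part of Theorem \ref{simult}(1) follows in the same way.

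For the divergence part of Theorem \ref{simult}(2) we may assume $\Psi(n)\leq2^{-n}$. When $\Psi(n)>0$ put $s=\lceil-\log\Psi(n)\rceil$, keeping only the largest $n$ for each $s$. At level $n$ we use all $u$ with $\sum u_j=s$ and $\min u_j\geq s/2d$. There are $\gg n^{d-1}$ of these, so Theorem \ref{boxes} applies again.

The convergence parts follow from the Borel--Cantelli lemma. In (2) we may assume $\Psi(n)\geq4^{-n}$, and then a bounded part of $\{\prod|x_j|\leq\Psi(n)\}$ has volume $O(n^{d-1}\Psi(n))$.
\end{proof}

\subsection{Equidistribution at the mean spacing}
Fix $\lambda$ satisfying (A), (B) and (C). Let $\varphi$ be the square of a smooth, even, compactly supported function, with $\int\varphi=1$ and $\varphi>0$ on $5B(0)$. Put $\varphi_t(x)=e^{\la t\ra}\varphi(e^{t_1}x_1,\ldots,e^{t_r}x_r)$.

\begin{prop}\label{LLN}
There is $C$ such that for every $L\geq1$,
$$\|\mu_n*\varphi_t-f*\varphi_t\|_1\leq CL^{-1/2}+o(1)\qquad(n\to\infty),$$
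uniformly over $t\in[0,\infty)^r$ with $e^{-\la t\ra}=Lm^{-n}$.
\end{prop}

\begin{proof}
Write $F=\mu_n*\varphi_t=\sum_XF_X$, where $F_X(x)=m^{-n}\varphi_t(x-S(X))=O(1/L)$. Let $F^{i,a}$ be the part of this sum with $X_i=a$. Then
$$\frac1n\sum_{i=1}^n\sum_{a\in D}(mF^{i,a}-F)^2=m^2\sum_{X,Y}F_XF_Y\Big(\frac{\#\{i:X_i=Y_i\}}{n}-\frac1m\Big).$$
Divide by $F$ and integrate over $\{F>0\}$. The terms with $X=Y$ contribute $O(1/L)$. Those in which $X$ is exceptional in (C) contribute $o(1)$. The rest contribute $O(\eta)$, and $\eta$ is arbitrary. Put $g=\sqrt F$. Since $(\sqrt a-\sqrt b)^2\leq(a-b)^2/b$, we obtain
$$\frac1n\sum_{i,a}\big\|\sqrt{mF^{i,a}}-g\big\|_2^2\ll L^{-1}+o(1).$$
If $a-b=v$ then $F^{i,a}$ is the translate of $F^{i,b}$ by $\lambda^iv$. Hence
$$\frac1n\sum_i\|g-g(\cdot+\lambda^iv)\|_2^2\ll L^{-1}+o(1).$$

Fix $\alpha>0$ with $\max|\lambda_j|<e^{-2\alpha}$. The Cauchy--Schwarz inequality gives $\|\nabla g\|_2\leq\|\nabla\sqrt{\varphi_t}\|_2\ll m^n$, so frequencies beyond $m^{2n}$ carry $o(1)$ of the mass of $|\widehat g|^2$. By Plancherel's theorem and (B),
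$$\int_{|\xi|\geq e^{\alpha n}}|\widehat g|^2\ll L^{-1}+o(1).$$
Thus $\|g-g(\cdot+y)\|_2\ll L^{-1/2}+o(1)$ for $y=O(e^{-2\alpha n})$. As $\|g\|_2=1$, the same bound holds for $\|F-F(\cdot+y)\|_1$. With $s=(2\alpha n,\ldots,2\alpha n)$, it therefore holds for $\|F-F*\varphi_s\|_1$.

Finally, $\mu$ is the convolution of $\mu_n$ with a measure supported within $o(e^{-2\alpha n})$ of the origin. By (A), $\mu_n*\varphi_s\to f$ in $L^1$, and so $\|F*\varphi_s-f*\varphi_t\|_1\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{boxes}}
The first assertion follows from a standard argument (see \cite{MS,Shm}). The set $E=\{f>0\}$ contains $S(X)+\lambda^kE$, up to a null set, for every $X\in D^k$. So if $B$ is a large ball, $E$ occupies a fixed positive proportion of $x+\lambda^kB$ for all $x\in K$ and all $k$. The density theorem holds for the nested symmetric convex sets $\lambda^kB$, and hence $K\setminus E$ is null.

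For the second assertion we may assume $m^{n(u)}e^{-\la u\ra}\leq1$ for all $u$. Indeed, if this fails infinitely often, we pass to a sparse sequence of such $u$ and increase $u_1$ until this quantity lies in $[e^{-2},1]$. We may also discard the $u$ for which $n(u)$ is below any given bound, as they contribute a finite sum.

Let $x_0$ be a Lebesgue point of $f$ with $f_0:=f(x_0)>0$. Let $\varepsilon_0$ be a small constant, and let $Q$ be any ball centred at $x_0$ so small that $\int_Q|f-f_0|\leq\varepsilon_0f_0|Q|$. In what follows $\varepsilon_0$ and the implied constants depend only on $d$ and $\varphi$. By Proposition \ref{LLN} we can choose $L$, and then a large $T$, such that for large $n$
\begin{equation}\label{flat}
\int_Q|\mu_n*\varphi_t-f_0|\leq2\varepsilon_0f_0|Q|\qquad\text{if }\min t_j\geq T\text{ and }e^{-\la t\ra}=Lm^{-n}.
\end{equation}

\emph{Claim.} Let $n$ be large, and take $r$ boxes $B(t)$ with $\min t_j\geq T$ and $e^{-\la t\ra}\leq Lm^{-n}$. Then there is $Z\subseteq\Sigma_n\cap\frac12Q$, with $\#Z\asymp|Q|m^n/L$, such that no difference of two distinct points of $Z$ lies in any of the boxes $4B(t)$.

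After enlarging the boxes we may assume that \eqref{flat} applies to them. Call a word $X$ with $S(X)\in\frac12Q$ \emph{crowded} for $t$ if more than $C_1f_0L$ words have their sum in $S(X)+4B(t)$. If $C_1$ is a large constant, then $F:=\mu_n*\varphi_t\geq2f_0$ on $S(X)+B(t)$ for every crowded $X$. So the proportion of crowded words is
$$\ll\int_{Q\cap\{F\geq2f_0\}}F\leq4\varepsilon_0f_0|Q|.$$
On the other hand $\mu_n(\frac12Q)\gg f_0|Q|$. Hence $\gg f_0|Q|m^n$ words have their sum in $\frac12Q$ and are crowded for none of the boxes. Selecting among them greedily proves the claim.

Put $p_u=m^{n(u)}e^{-\la u\ra}/L\leq1$. We may assume $\min u_j\geq T$. For each $j$ form a box by replacing $u_j$ with $\max(T,u_j+d_j^{-1}\log p_u)$, leaving the other coordinates of $u$ unchanged. Let $Z_u$ be the set given by the claim for these $r$ boxes at level $n(u)$, and let
$$E_u:=Z_u+b(u)+B(u).$$
This is a disjoint union of boxes, and $|E_u|\asymp p_u|Q|$.

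Suppose $u'_j\geq u_j$. Each translate of $\K_j$ meets $E_{u'}$ in balls of radius $e^{-u'_j}$, whose centres are at least $\min(e^{-T},e^{-u_j'}p_{u'}^{-1/d_j})$ apart. Within a ball of radius $e^{-u_j}$ these occupy a proportion $\ll p_{u'}+e^{-(u_j'-u_j)}$. By Fubini's theorem the same bound holds for $|E_u\cap E_{u'}|/|E_u|$. Choosing $j$ to maximise $|u_j-u_j'|$, and exchanging $u$ and $u'$ if necessary, we get
$$|E_u\cap E_{u'}|\ll|Q|\big(p_up_{u'}+(p_u+p_{u'})e^{-\|u-u'\|_\infty}\big).$$
Summed over $u,u'$ in any finite set, this is $\ll|Q|((\sum p_u)^2+\sum p_u)$. Since $\sum p_u=\infty$, the second moment form of the Borel--Cantelli lemma \cite{KS} gives $|Q\cap\limsup E_u|\gg|Q|$.

So the set of points with infinitely many approximations has positive lower density at almost every $x_0\in K$. By the Lebesgue density theorem it contains almost all of $K$. \qed

\section{Tangencies between level $n$ sums}\label{s3}

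Fix a compact set $U\subset\Lambda$, a finite subset $\cD$ of the rational span of $D$, and constants $h\geq\log m$ and $C_0$. Constants in this section may depend on these. There is $\kappa_0>0$ with $h+\log\mathrm{Nm}(\lambda)\geq\kappa_0$ on $U$.

For $X\in\cD^n$ let $X^j(z)=\sum_i(X_i)_jz^i$, so that $S_\lambda(X)=(X^j(\lambda_j))_j$. We write $\partial X^j$ for the derivative of this polynomial, and $X_{\leq k}$ for the prefix of length $k$. Given $\cX\subseteq\cD^n$, let $\nu$ be the uniform probability measure on $\cX$. We call $\cX$ \emph{$\varepsilon$-regular} if for every $k\leq n$ its words have at most $e^{hk+\varepsilon n}$ prefixes of length $k$, each of $\nu$-measure at most $e^{-hk+\varepsilon n}$.

\begin{prop}\label{tangent}
There is $c\in(0,1)$ such that for every sufficiently small $\theta>0$ there is $\varepsilon>0$ with the following property. Let $n$ be large, let $\cX$ be $\varepsilon$-regular, and let $t\in[-C_0,C_0n]^r$ and $j$ satisfy $t_j\geq3\theta n$. Then, for $(\lambda,X)\in U\times\cX$ outside a set of $\Leb\otimes\nu$ measure $e^{-\varepsilon n}$, the set
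$$\mathcal{T}(\lambda,X):=\big\{Y\in\cX:S_\lambda(Y)-S_\lambda(X)\in B(t),\ |\partial Y^j(\lambda_j)-\partial X^j(\lambda_j)|\leq e^{-\theta n}\big\}$$
either equals $\{X\}$ or has $\nu$-measure at most $e^{-\la t\ra-c\theta n}$.
\end{prop}

\subsection{Two preliminary lemmas}
Differences of words can have multiple zeros, but only of bounded order.

\begin{lemma}\label{zeros}
Suppose the longest common prefix of $X,Y\in\cD^n$ has length $k<n$. Let $g$ be $Y^j-X^j$ or its derivative. Then $g(s)=u(s)\prod_l(s-z_l)$, with at most $p_0=O(1)$ factors and $|z_l|<1$, where
$$1\ll|u(s)|/|\lambda_j|^k\ll n,\qquad|u'(s)|\ll n|u(s)|$$
for $\lambda\in U$, large $n$ and complex $s$ with $|s-\lambda_j|\leq1/n$. If $\K_j=\R$ then $u$ is real.
\end{lemma}

\begin{proof}
We have $g(s)=as^{k'}G(s)$, where $k'\in\{k,k+1\}$, $1\ll|a|\ll n$, and $G(s)=1+\sum_{i\geq1}b_is^i$ with $b_i=O(i)$. Choose $\rho<1$ larger than all $|\lambda_j|$ with $\lambda\in U$, and let the $z_l$ be the zeros of $G$ in $|s|<\rho$. Jensen's formula bounds their number. The quotient $G(s)/\prod(s-z_l)$ is bounded in this disc by the maximum principle on a larger disc. It has no zeros there and has modulus at least $1$ at the origin. Harnack's inequality and Cauchy's estimate finish the proof.
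\end{proof}

We write $H$ for Shannon entropy and $I$ for mutual information. For $y\in\K_j$, let $[y]_a$ be the cell containing $y$ in a grid of mesh $e^{-a}$. Changing to a grid of comparable mesh changes entropies by $O(1)$. The next lemma is an entropy form of C\'ordoba's argument.

\begin{lemma}\label{kakeya}
Let $\ell\geq2$ and $1\leq p\leq p_0$. Let $\zeta,\sigma,s$ be bounded random points of the lattice of mesh $e^{-\ell}$ in $\K_j$, with $|\zeta|\asymp1$. Put $\Delta=2d_j\ell-H(\sigma)-H(s\mid\zeta,\sigma)$. Then
$$H\big([\zeta(s-\sigma)^p]_\ell\mid s\big)\geq d_j\ell-O(|\Delta|+\log\ell).$$
\end{lemma}

\begin{proof}
In this proof we omit errors $O(|\Delta|+\log\ell)$. Thus $H(\sigma)$, $H(s)$ and $H(s\mid\zeta,\sigma)$ all equal $d_j\ell$. For bounded random lattice points $a,b$ put
$$\mathcal{E}(a,b)=-d_j\E\log\max(|a-b|,e^{-\ell}).$$
Revealing the dyadic size of $|a-b|$ shows that $H(a\mid b)\leq d_j\ell-\mathcal{E}(a,b)$. In particular $\mathcal{E}(s,\sigma)$ is negligible.

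Let $\Gamma=(\zeta,\sigma)$ and $y=[\zeta(s-\sigma)^p]_\ell$. Let $\Gamma'=(\zeta',\sigma')$ be a conditionally independent copy of $\Gamma$ given $(s,y)$. Computing $H(\Gamma,\Gamma',s)$ in two ways gives
\begin{equation}\label{twoways}
H(s,y)=2H(s\mid\Gamma)+I(\Gamma;\Gamma')-H(s\mid\Gamma,\Gamma').
\end{equation}
Here $I(\Gamma;\Gamma')\geq H(\sigma)-H(\sigma\mid\sigma')\geq\mathcal{E}(\sigma,\sigma')$.

Now fix $\Gamma,\Gamma'$ with $\sigma\neq\sigma'$, and the dyadic size $\rho>0$ of $|s-\sigma|$. The number $(s-\sigma')/(s-\sigma)=1+(\sigma-\sigma')/(s-\sigma)$ lies within $O(e^{-\ell}\rho^{-p})$ of a $p$-th root of $\zeta/\zeta'$. This confines $s$ to $p$ sets of diameter $O(e^{-\ell}\rho^{-p}/|\sigma-\sigma'|)$. The cases $\sigma=\sigma'$ and $s=\sigma$ being trivial, we obtain
$$H(s\mid\Gamma,\Gamma')\leq\mathcal{E}(\sigma,\sigma')+p\,\mathcal{E}(s,\sigma).$$
So \eqref{twoways} gives $H(s,y)\geq2d_j\ell$, as required.
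\end{proof}

\subsection{The hairbrush}
We will prove Proposition \ref{tangent} by contradiction. We therefore work along a sequence $n\to\infty$ with $o(1)$-regular sets $\cX$, and pass to subsequences freely. Fix $\lambda^\circ\in U$ and put $\chi_j=-\log|\lambda_j^\circ|$.

A random pair $(\lambda,Y)\in U\times\cX$ is \emph{admissible} if $\lambda=\lambda^\circ+o(1)$ and its law is at most $e^{o(n)}\Leb\otimes\nu$. A random triple $(\lambda,X,Y)$ is a \emph{$k$-triple} if $(\lambda,X)$ and $(\lambda,Y)$ are admissible, and the longest common prefix of $X$ and $Y$ always has length $k=k(n)<n$.

Let $\cC$ be a partition of $\cX$ depending measurably on $\lambda$, and let $\cC(Y)$ be the cell containing $Y$. Relative entropy decreases under maps, so every admissible pair satisfies
\begin{equation}\label{massent}
H(\cC(Y)\mid\lambda)\geq-\E\log\nu(\cC(Y))-o(n).
\end{equation}
By regularity it follows that $H(Y_{\leq k}\mid\lambda)=hk+o(n)$.

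\begin{lemma}\label{select}
Let $T=O(n)$. Suppose that for every $k$, every $k$-triple with $Y\in\cC(X)$ satisfies
$$H(\cC(Y),Y_{\leq k}\mid\lambda)\geq T-o(n).$$
\begin{enumerate}
\item For fixed $\varepsilon>0$, there is no set of pairs $(\lambda,X)$ of measure $e^{-o(n)}$, with $\lambda=\lambda^\circ+o(1)$, on which $\#\cC(X)\geq2$ and $\nu(\cC(X))\geq e^{-T+\varepsilon n}$.
\item If $T\leq hn$, then $H(\cC(Y)\mid\lambda)\geq T-o(n)$ for every admissible pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a set as in (1) exists. For each of its elements there is a $k$ such that a proportion at least $1/2n$ of $\cC(X)$ first differs from $X$ in position $k+1$. Pass to a subset of measure $e^{-o(n)}$ on which $k$ is constant. Choose $(\lambda,X)$ uniformly from this subset, and $Y$ uniformly from those words. Given $(\lambda,X)$, the law of $Y$ is at most $2n$ times the uniform measure on the cell, so we have a $k$-triple. Every value taken by $(\cC(Y),Y_{\leq k})$ corresponds to a set of measure at least $e^{-T+\varepsilon n}/2n$. The entropy in the hypothesis is thus at most $T-\varepsilon n+o(n)$, a contradiction.

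If $T\leq hn$, a cell of measure at least $e^{-T+\varepsilon n}$ has at least two elements. By (1), an admissible pair lies in such a cell with probability $o(1)$. Now use \eqref{massent}.
\end{proof}

The following lemma is the main step. It says that collisions at one scale force full entropy at coarser scales, whatever their order of contact.

\begin{lemma}\label{hair}
Let $(\lambda,X,Y)$ be a $k$-triple and put $z=\lambda_j$. Let $G_Y$ denote either $Y^j$ or $\partial Y^j$, and put $g=G_Y-G_X$. Suppose that $k\chi_j\leq a\leq b=O(n)$ and $g(z)=O(e^{-b})$.

Let $W(\lambda,Y)$ be finite-valued with the following property. Suppose $\tilde\lambda$ is obtained from $\lambda$ by replacing $z$ with $\tilde z$, where $|\tilde z-z|\leq1/n$ and $|g|\leq e^{-a}$ on the complex disc $|s-z|\leq|\tilde z-z|$. Then $W(\tilde\lambda,Y)$ lies in a set of bounded size determined by $(\tilde\lambda,X)$.

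Under these assumptions,
$$H\big([G_Y(z)]_b\mid\lambda,W,[G_Y(z)]_a\big)\geq d_j(b-a)-o(n).$$
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and put $\ell=\varepsilon n$. Consider the scales $a'=a+\ell,a+2\ell,\ldots$ up to $b-\ell$. In the notation of Lemma \ref{zeros} let
$$M(R)=|u(z)|\prod_l\max(R,|z-z_l|).$$
Then $M(0)=O(e^{-b})$ and $M(1)\geq e^{-a-o(n)}$. For each $a'$ let $R<1$ be the largest power of two with $M(R)\leq e^{-a'}$, so that $M(R)\asymp e^{-a'}$. Call $a'$ \emph{good} if $R\leq e^{-2\ell}$ and no $|z-z_l|$ lies in $[Re^{-\ell},Re^\ell]$. Successive values of $R$ differ by a factor $\gg e^{\ell/p_0}$, so all but $O(1)$ scales are good.

At a good scale let $p$ be the number of zeros $z_l$ within $R$ of $z$. Then $p\geq1$ because $M(R)>M(0)$, and
\begin{equation}\label{monomial}
g(s)=e^{-a'}\Big(\zeta\Big(\frac{s-z}{R}\Big)^p+O(e^{-\ell})\Big)\qquad(|s-z|\leq2R),
\end{equation}
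where $\zeta\in\K_j$ and $|\zeta|\asymp1$. By the chain rule, and since $\varepsilon$ is arbitrary, it suffices to prove that
\begin{equation}\label{oneblock}
H\big([G_Y(z)]_{a'+\ell}\mid\lambda,W,[G_Y(z)]_{a'}\big)\geq d_j\ell\,\mathbb{P}(a'\text{ is good})-o(n).
\end{equation}

We condition on $a'$ being good, and on the values of $R$ and $p$. These data take $O(n)$ values. So the conditional laws of $(\lambda,X)$ and $(\lambda,Y)$ are at most $e^\Delta\Leb\otimes\nu$, where $\Delta\geq1$ and the average of $\Delta$ over the conditioning is $o(n)$. Let $J\subset\K_j$ be the dyadic cell of side $R$ containing $z$. Let $\hat\lambda$ consist of $J$ and the coordinates of $\lambda$ other than $z$. By the chain rule, the law of $z$ given $(\hat\lambda,X)$ has mean relative entropy $O(\Delta)$ with respect to the uniform measure on $J$. The same is true given $(\hat\lambda,Y)$.

Draw $\tilde z$ from the law of $z$ given $(\hat\lambda,Y)$, conditionally independently of $(X,z)$. Then $(\tilde\lambda,Y)$ has the same law as $(\lambda,Y)$, so we may compute the entropy in \eqref{oneblock} at $\tilde\lambda$. By \eqref{monomial} and our hypothesis, $(\tilde\lambda,X)$ determines $W(\tilde\lambda,Y)$ and $[G_Y(\tilde z)]_{a'}$ up to boundedly many choices. It also determines $G_X(\tilde z)$. The entropy is therefore at least
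$$H\Big(\Big[\zeta\Big(\frac{\tilde z-z}{R}\Big)^p\Big]_\ell\ \Big|\ \tilde z,\hat\lambda,X\Big)-O(1).$$

Rescale $J$ to unit size, and round $z$, $\tilde z$ and $\zeta$ to the lattice of mesh $e^{-\ell}$. Call the rounded images of the first two $\sigma$ and $s$. The relative entropy bounds give
$$H(\sigma\mid\hat\lambda,X)\geq d_j\ell-O(\Delta),\quad H(s\mid\lambda,X,Y)\geq d_j\ell-O(\Delta),\quad I(\tilde z;z,Y\mid\hat\lambda,X)=O(\Delta).$$
By the third bound, conditioning on $s$ in place of $\tilde z$ costs $O(\Delta)$. By the first two, Lemma \ref{kakeya}, applied conditionally on $(\hat\lambda,X)$, shows that the entropy is at least $d_j\ell-O(\Delta+\log n)$. Averaging gives \eqref{oneblock}.
\end{proof}

\subsection{Proof of Proposition \ref{tangent}}
Suppose the conclusion fails for some small $\theta$. Then along a sequence of $o(1)$-regular sets the exceptional set has measure $e^{-o(n)}$. Restricting $\lambda$ to a cube of side $1/n$ and passing to a subsequence, we may assume that $\lambda=\lambda^\circ+o(1)$ on this set and that $j$ is fixed. Put
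$$\tau=\theta n,\quad z=\lambda_j,\quad y=Y^j(z),\quad y'=\partial Y^j(z),\quad P=Y^j-X^j.$$
We omit errors $o(n)$. The positive constants $c_1,c_2,c_3$ below do not depend on $\theta$ or $\lambda^\circ$. Note that $W$ in Lemma \ref{hair} may always include $Y_{\leq k}$, and any cell that $X$ and $Y$ share in a coordinate that is not being varied.

\emph{Step 1.} Put $n_1=\lfloor\tau/\chi_j\rfloor$. We claim that every admissible pair satisfies
\begin{equation}\label{step1}
H([y]_{2\tau}\mid\lambda,Y_{\leq n_1})\geq d_j\tau.
\end{equation}
Partition $\cX$ according to $(Y_{\leq n_1},[y]_{2\tau})$. A $k$-triple in a common cell has $k\geq n_1$. Lemma \ref{hair}, or the trivial bound if $k\chi_j>2\tau$, gives
$$H(Y_{\leq k},[y]_{2\tau}\mid\lambda)\geq hk+d_j(2\tau-k\chi_j)\geq hn_1+d_j\tau.$$
Now apply Lemma \ref{select}(2).

\emph{Step 2.} We claim that every admissible pair satisfies
\begin{equation}\label{step2}
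H([y]_\tau,[y']_\tau\mid\lambda)\geq d_j\tau+c_1\tau.
\end{equation}
Partition according to $([y]_\tau,[y']_\tau)$, and take a $k$-triple in a common cell. As in Step 1, $H(Y_{\leq k},[y]_\tau\mid\lambda)\geq d_j\tau+\kappa_0k$. This is enough if $k\chi_j\geq\tau/2$.

Otherwise put $\rho=e^{-\tau/(4p_0)}$. By Lemma \ref{zeros}, the maximum of $|P|$ on the disc of radius $\rho$ about $z$ is at least $e^{-3\tau/4-o(n)}$, whereas $P(z)=O(e^{-\tau})$. So a disc about $z$ on which $|P'|\leq e^{-\tau}/\rho$ has radius less than $\rho$, and $P=O(e^{-\tau})$ on it. We may therefore apply Lemma \ref{hair} with $g=P'$, $e^{-a}=e^{-\tau}/\rho$, $b=\tau$ and $W=(Y_{\leq k},[y]_\tau)$. It shows that $[y']_\tau$ adds entropy at least $\tau/(4p_0)$. Lemma \ref{select}(2) now gives \eqref{step2}.

Together with $\lambda$, the prefix $Y_{\leq n_1}$ determines $[y]_\tau$ and $[y']_\tau$ up to $e^{o(n)}$ choices. So \eqref{step1} and \eqref{step2} combine to give
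\begin{equation}\label{coarse}
H([y]_{2\tau},[y']_\tau\mid\lambda)\geq2d_j\tau+c_1\tau.
\end{equation}

\emph{Step 3.} Let $\cC$ record the cells of $S_\lambda(Y)$ and $y'$ in grids of mesh $5e^{-t_i}$ and $5e^{-\tau}$. For one of boundedly many shifts of these grids we have $\mathcal{T}(\lambda,X)\subseteq\cC(X)$, and we may assume that the same shift works throughout the exceptional set. We show that every $k$-triple in a common cell satisfies
\begin{equation}\label{goal}
H(\cC(Y),Y_{\leq k}\mid\lambda)\geq\la t\ra+c_3\tau.
\end{equation}
For $c<c_3$ this contradicts Lemma \ref{select}(1).

Applying Lemma \ref{hair} to each coordinate in turn gives the lower bound
$$hk+\sum_id_i(t_i-k\chi_i)\geq\la t\ra+\kappa_0k.$$
This proves \eqref{goal} when $k\geq c_2\tau$, where $c_2$ is a small constant.

Suppose $k<c_2\tau$. We have $P'(z)=O(e^{-\tau})$ and $P''=O(1)$. It follows that $P'=O(e^{-\tau})$ on any small disc about $z$ on which $|P|\leq e^{-2\tau}$. This is immediate if the radius is at most $e^{-\tau}$. Otherwise apply Cauchy's estimate at distance $e^{-\tau}$ from the boundary. So Lemma \ref{hair} applies with $g=P$, $a=2\tau$, $b=t_j$ and $W=[y']_\tau$. With \eqref{coarse} it gives
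$$H([y]_{t_j},[y']_\tau\mid\lambda)\geq d_jt_j+c_1\tau.$$
By Lemma \ref{hair} again, each remaining coordinate adds at least $d_i(t_i-k\chi_i)$. The total is $\la t\ra+c_1\tau-O(c_2\tau)$, which proves \eqref{goal}. \qed

\section{Proof of Proposition \ref{typical}}\label{s4}

It suffices to work on a compact set $U\subset\Lambda$. We keep the notation of Section \ref{s3}. If $\sigma$ is a measure on words, $\sigma_\lambda$ denotes its image under $S_\lambda$.

\begin{lemma}\label{smooth}
Let $\alpha>0$, and let $\psi$ be a Schwartz function with $\widehat\psi$ compactly supported in $V\setminus\{0\}$. For $t\in\R$ put $\psi_t(x)=e^{dt}\psi(e^tx)$. There is $\varepsilon>0$ such that
$$\int_U\|\nu_\lambda*\psi_t\|_1\,d\lambda\leq e^{-\varepsilon n}$$
whenever $n$ is large, $\cX$ is $\varepsilon$-regular and $\alpha n\leq t\leq(h-\alpha)n/d$.
\end{lemma}

\begin{proof}
By a partition of unity we may assume $|\xi_j|\gg1$ on the support of $\widehat\psi$, for some $j$. Take a small $\theta\leq\alpha/4$ and put $\gamma=c\theta/(4d)$. Apply Proposition \ref{tangent} on a compact neighbourhood $U'$ of $U$, with every $t_i$ equal to $t-2\gamma n$. For $\lambda\in U'$, let $\sigma$ be the restriction of $\nu$ to the words that are not exceptional at $\lambda$. For these words
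\begin{equation}\label{few}
\nu(\mathcal{T}(\lambda,X))\leq\max\big(1/\#\cX,\ e^{-dt-c\theta n/2}\big)\leq e^{-dt-c'n}
\end{equation}
with $c'>0$.

Let $\rho=e^{-t+(\theta+\gamma)n}$, so that $e^t\rho^2\leq1$. For $s\in\K_j$ let $\lambda(s)$ be obtained by adding $\rho s$ to $\lambda_j$. Let $w$ be a smooth compactly supported probability density on $\K_j$. Then
$$\int\|\sigma_{\lambda(s)}*\psi_t\|_2^2\,w(s)\,ds=\sum_{X,Y}\sigma(X)\sigma(Y)\iint|\widehat\psi(e^{-t}\xi)|^2e^{2\pi i\xi\cdot S_{\lambda(s)}(Y-X)}w(s)\,ds\,d\xi.$$
Each double integral is $O(e^{dt})$, so by \eqref{few} the pairs with $Y\in\mathcal{T}(\lambda,X)$ contribute $O(e^{-c'n})$.

Every other double integral is smaller than any exponential in $n$. Indeed, if the derivatives at $\lambda_j$ differ by more than $e^{-\theta n}$, then the phase is an affine function of $s$ with gradient $\gg e^{\gamma n}$, plus a function with bounded derivatives, and we integrate by parts in $s$. If they do not, then $|S_\lambda(Y-X)|>e^{-t+2\gamma n}$, and this vector moves by only $O(e^{-t+\gamma n})$ as $s$ varies. In that case we integrate by parts in $\xi$.

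Our measures have bounded support, so the $L^2$ estimate gives an exponentially small bound in $L^1$. The mass of $\nu-\sigma$ is exponentially small on average over $\lambda$. Integrating over $U'$ completes the proof.
\end{proof}

\begin{proof}[Proof of (A)]
Take a Littlewood--Paley decomposition $\mu=\mu*\psi^0+\sum_{t\in\N}\mu*\psi_t$, with $\psi^0$ a Schwartz function. Apply Lemma \ref{smooth} with $\cX=D^n$, $h=\log m$ and $n=\lceil2dt/\log m\rceil$. Since $\mu_n$ is a convolution factor of $\mu$, we obtain $\sum_t\|\mu*\psi_t\|_1<\infty$ for almost every $\lambda$.
\end{proof}

\begin{proof}[Proof of (B)]
We may assume that $\alpha$ is small and rational. Let $q=m^{3d}$, $\cD=\{0,v,\ldots,(q-1)v\}$ and $h=\log q$. Choose $\psi$ with $\widehat\psi=1$ on $\{1/e\leq|\xi|\leq e\}$, and let $\varepsilon$ be given by Lemma \ref{smooth}.

For $J\subseteq\{1,\ldots,n\}$ let $\nu^J$ be the uniform measure on the words in $\cD^n$ that vanish outside $J$. We allow only those $J$ that omit at most $\varepsilon'n$ indices. If $\varepsilon'$ is small, these sets of words are $\varepsilon$-regular and there are at most $e^{\varepsilon n/4}$ of them. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\lambda$ and all large $n$,
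\begin{equation}\label{decay}
|\widehat{\nu^J_\lambda}(\xi)|\leq e^{-\varepsilon n/2}\qquad\text{for all such }J\text{ and all }e^{\alpha n}\leq|\xi|\leq m^{2n}.
\end{equation}

Suppose the average in (B) is less than $\gamma$ for some $\xi$. Put $\theta_i=\xi\cdot\lambda^iv$ and $J=\{i:|\sin\pi\theta_i|\leq1/q\}$. Then $J$ omits at most $q^2\gamma n$ indices, and
$$|\widehat{\nu^J_\lambda}(\xi)|=\prod_{i\in J}\Big|\frac{\sin\pi q\theta_i}{q\sin\pi\theta_i}\Big|\geq e^{-O(q^2\gamma n)}.$$
For small $\gamma$ this contradicts \eqref{decay}.
\end{proof}

\begin{proof}[Proof of (C)]
It suffices to treat countably many pairs $(\eta,\cD)$, so we fix one. Take a small $\theta$ with $3d\theta<\eta^2/2$, and let $\varepsilon_1$ be given by Proposition \ref{tangent} with $h=\log m$. Let $\cX$ consist of the words with at most $\varepsilon n$ letters outside $D$. If $\varepsilon$ is small enough, then $\cX$ is $\varepsilon_1$-regular and
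$$\#\cX\leq m^ne^{\min(\varepsilon_1,c\theta)n/2}.$$
By Hoeffding's inequality we may also assume that, for each $X\in D^n$, at most $m^ne^{-\eta^2n}$ words $Y\in\cX$ violate the conclusion of (C).

The differences $S_\lambda(Y)-S_\lambda(X)$ allowed in (C) are covered by $O(n^r)$ boxes $B(t)$ with $t\in[-C_0,C_0n]^r$ and $e^{-\la t\ra}\ll nm^{-n}$. Fix one of these boxes. We have $e^{-\la t\ra-c\theta n}<1/\#\cX$, so the second alternative in Proposition \ref{tangent} cannot occur. Hence, apart from an exponentially small proportion of $(\lambda,X)\in U\times D^n$, every $Y\neq X$ with $S_\lambda(Y)-S_\lambda(X)\in B(t)$ satisfies
$$|\partial Y^j(\lambda_j)-\partial X^j(\lambda_j)|>e^{-\theta n}\qquad\text{for all }j\text{ with }t_j\geq3\theta n.$$

Now fix $X$ and $Y$. The polynomial $Y^j-X^j$ is at most $n$-to-one. So for each such $j$ these conditions confine $\lambda_j$ to a set of measure $O(ne^{-d_j(t_j-\theta n)})$. Using the trivial bound in the other coordinates, they confine $\lambda$ to a set of measure $O(n^re^{-\la t\ra+3d\theta n})$. Summing over the words $Y$ that violate the conclusion gives $O(n^{r+1}e^{-\eta^2n/2})$.

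Thus the proportion of bad words $X$ has an exponentially small integral over $U$. It therefore tends to zero for almost every $\lambda$.
\end{proof}

\section{Proof of Theorem \ref{poisson}}\label{s5}

Let $D=\{0,v\}$, identified with $\{0,1\}$, and put $\delta=2^{-n/d}$. As in Section \ref{s2}, we may fix $\lambda$ satisfying (A), (B) and (C). Changing the $i$-th letter of a word from $0$ to $1$ translates its sum by $\lambda^iv$. We pass to a limit that retains these symmetries, and show that they force it to be Poisson.

\subsection{The limiting system}
Let $x$ be uniform in a large ball whose interior contains $K$. It suffices to treat this law, since we can afterwards weight by a function of $x$. Let $i_1,i_2,\ldots$ be independent and uniform in $\{1,\ldots,n\}$. For finitely supported $w\in\Z^\N$ put $x_w=x+\sum_jw_j\lambda^{i_j}v$, and let $\Pi_w$ be the point process
$$\big\{\big(\delta^{-1}(S(X)-x_w),\,(X_{i_j})_{j\in\N}\big):X\in D^n\big\}\quad\text{in }V\times\{0,1\}^\N.$$
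These processes have bounded intensity. So along a subsequence $\omega=(x,(\Pi_w)_w)$ converges in law, and from now on $\omega$ denotes such a limit. We must identify the law of $x$ together with the positions in $\Pi_0$.

The law of $\omega$ is invariant under finite permutations of $\N$. Since $x_w-x\to0$ in probability, it is also invariant under the commuting maps
$$T_j(x,(\Pi_w)_w)=(x,(\Pi_{w+e_j})_w).$$
We write $T_ju=u\circ T_j$, and $\cI$ for the $\sigma$-algebra of events invariant under every $T_j$.

Changing the $j$-th mark gives a bijection between the points of $\Pi_w$ whose $j$-th mark is $0$ and the points of $\Pi_{w+e_j}$ whose $j$-th mark is $1$. If $(y,X)\in\Pi_w$ we call $(y,X-w)$ a \emph{particle}. A particle $(y,Z)$ is then present in $\Pi_w$ exactly when $Z+w\in\{0,1\}^\N$, and $T_j$ replaces $Z$ by $Z+e_j$. We usually denote a particle by $Z$ alone.

For a finite set $\tau$ of particles define
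$$\chi_j(\tau)=\prod_{Z\in\tau}(-1)^{Z_j},\qquad\kappa(\tau)=\lim_{k\to\infty}\frac1k\sum_{j\leq k}\chi_j(\tau).$$
The limit exists almost surely by exchangeability. For a function $\phi$ on $V$, let $\Pi_0(\phi)$ be its sum over the positions in $\Pi_0$.

\begin{lemma}\label{limit}
\begin{enumerate}
\item Almost surely each $\Pi_w$ is simple, $\kappa(\tau)=0$ when $\#\tau\in\{1,2\}$, and $\kappa(\tau)\neq1$ when $\#\tau=4$.
\item $\E[\Pi_0(\phi)\mid\cI]=f(x)\int\phi$ for every Borel $\phi\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Return to level $n$, and fix a bounded window and finitely many $w$. Since $x$ has bounded density, a given set of $o(2^n)$ words is seen in the window with probability $o(1)$. So we may ignore the words that are exceptional in (C), and those whose letters are not asymptotically balanced.

Regard $w$ as the word $\sum w_je_{i_j}$. If $X$ is seen in $\Pi_w$ and $X'$ in $\Pi_{w'}$, then the sum of $Y=X'-w'+w$ is within $O(\delta)$ of $S(X)$. Either $Y=X$, or by (C) the words agree in a proportion $1/2+O(\eta)$ of places.

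Next take four distinct words $Y^1=X,Y^2,Y^3,Y^4$ obtained in this way, and put
$$Y=\tfrac12(Y^2+Y^3+Y^4-X).$$
Again $S(Y)=S(X)+O(\delta)$. Where the four letters are equal we have $Y_i=X_i$, and where two are $0$ and two are $1$ we have $Y_i=1-X_i$. Suppose these two cases cover all but $\varepsilon n$ places. The pairwise agreements force the first case to have frequency $1/4+O(\eta+\varepsilon)$. This contradicts (C), applied with an alphabet of half-integers.

The marks are independent samples of the letters. By Hoeffding's inequality, the bounds just proved transfer to averages over the first $k$ marks, with a probability of failure that is exponentially small in $k$ as $n\to\infty$. This proves (1).

(2) Let $\phi\geq0$ be smooth with compact support, and let $u=\min(\Pi_0(\phi),R)$. Let $u'$ be defined in the same way from a translate of $\phi$, and put $g=u-u'$. At level $n$ these are functions of $x$, bounded in $L^2$. As $u'$ is a translate of $u$ by $O(\delta)$, the mass of $|\widehat g|^2$ on $|\xi|\leq e^{\alpha n}$ is $o(1)$ for small $\alpha$. As $\|u-u(\cdot+y)\|_2^2\ll|y|/\delta$, so is its mass on $|\xi|\geq4^n$. By (B), in the limit
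$$\|\E[g\mid\cI]\|_2^2\leq\Big\|\prod_{j\leq k}\frac{1+T_j}{2}\,g\Big\|_2^2\ll(1-\gamma)^k$$
for every $k$. Hence $\E[g\mid\cI]=0$.

Letting $R\to\infty$, we see that the intensity of $\Pi_0$ given $\cI$ is translation invariant. It therefore equals $\rho\,\Leb$ for some random $\rho$. Proposition \ref{LLN} gives $\E|\rho-f(x)|\ll L^{-1/2}$ for every $L$, so $\rho=f(x)$.
\end{proof}

From now on we condition on $f(x)$ being at most a large constant, and consider only particles whose position lies in a fixed large ball. Let $N$ be the number of these in $\Pi_0$. A function is \emph{symmetric} if it is invariant under finite permutations of $\N$. A symmetric function fixed by $T_1$ is $\cI$-measurable.

If all particles of $\tau$ have $Z_j=0$, let $U_j(\omega,\tau)=(T_j\omega,\tau+e_j)$. If they all have $Z_j=1$, let $U_j(\omega,\tau)=(T_j^{-1}\omega,\tau-e_j)$. In these two cases we say that $\tau$ is \emph{constant at $j$}. Where it is defined, $U_j$ is an involution preserving the measure $\E\sum_{\tau\subseteq\Pi_0}$.

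For a function $g(\omega,Z)$ write $\Sigma g=\sum_{Z\in\Pi_0}g(\omega,Z)$. If $g\circ U_j=g$, then $T_j\Sigma(g1_{Z_j=1})=\Sigma(g1_{Z_j=0})$. Equivalently,
\begin{equation}\label{flip}
(T_j-1)\Sigma g=(T_j+1)\Sigma(g\chi_j).
\end{equation}

For $c\in\N$ define
$$M_c=\lim_{k\to\infty}\frac1k\sum_{j\leq k}(T_j^c+T_j^{-c}),\qquad M=M_1.$$
By exchangeability the limit exists on functions that involve only finitely many indices, and hence strongly on $L^p$ for $1\leq p<\infty$. These operators commute with the $T_j$ and with permutations, and are self-adjoint on $L^2$.

Let $\mathcal{H}_p$ be the space of symmetric functions $g(\omega,\tau)$ of $p$-element subsets $\tau\subseteq\Pi_0$, with $\|g\|^2=\E\sum_\tau|g|^2<\infty$. Put $Jg=\sum_\tau g(\omega,\tau)\chi_1(\tau)$. We call $g\in\mathcal{H}_1$ \emph{stable} if $g\circ U_j=g$ for all $j$.

\begin{lemma}\label{intertwine}
Suppose $\kappa$ vanishes almost surely on non-empty sets of at most $2p$ particles. Then $J:\mathcal{H}_p\to L^2$ is an isometry, and $MJ=JP_p$ for a self-adjoint operator $P_p$ of norm at most $2^{1-p}$. The fixed vectors of $P_1$ are the stable functions. Moreover $M_cJ=0$ for $c\geq2$.
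\end{lemma}

\begin{proof}
Let a weight $F(\omega,\tau,\tau')$ be invariant under finite permutations of a cofinite set of indices containing $1$. Averaging over these indices gives
\begin{equation}\label{orth}
\E\sum_{\tau,\tau'}F\chi_1(\tau)\chi_1(\tau')=\E\sum_{\tau,\tau'}F\kappa(\tau\triangle\tau')=\E\sum_\tau F(\omega,\tau,\tau).
\end{equation}
Here $\tau,\tau'$ range over $p$-element subsets of finitely many $\Pi_w$, with each $w$ supported off that set of indices. To justify this one first truncates the weights and the numbers of points, which preserves the invariance. In particular $J$ is an isometry.

Let $V_jg=g\circ U_j$ when $\tau$ is constant at $j$, and $V_jg=0$ otherwise. For $j\geq2$, the function $(T_j+T_j^{-1})Jg$ is a sum over subsets of $\Pi_{e_j}$ and $\Pi_{-e_j}$. The subsets that also lie in $\Pi_0$ contribute $JV_jg$. Every other subset contains a particle with $Z_j\notin\{0,1\}$, and so occurs for only one $j$. By \eqref{orth} these remainders are bounded and orthogonal, so their average tends to zero. For $c\geq2$ there is only the remainder, whence $M_cJ=0$.

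The averages of $V_jg$ converge to the projection $P_pg$ of $V_jg$ onto the symmetric functions, so $MJ=JP_p$. By hypothesis, $\tau$ is constant at a proportion $2^{1-p}$ of all indices. Thus
$$|\la P_pg,g\ra|=|\la V_jg,g\ra|\leq\E\sum_{\tau\text{ constant at }j}|g|^2=2^{1-p}\|g\|^2.$$
When $p=1$ the operator $V_j$ is unitary, so $P_1g=g$ if and only if $V_jg=g$.
\end{proof}

So far we may use this lemma for $p=1$. The next result makes it available for all $p$.

\begin{lemma}\label{indep}
All moments of $N$ are finite, and almost surely $\kappa(\tau)=0$ for every non-empty finite set $\tau$.
\end{lemma}

\begin{proof}
Let $\mathbf 1\in\mathcal{H}_1$ be the constant function. By \eqref{flip}, $(T_1-1)N=(T_1+1)J\mathbf 1$, and $MJ\mathbf 1=J\mathbf 1$. So $(M-1)N$ is $\cI$-measurable, and it must equal the bounded function $\E[N\mid\cI]$. Hence
$$N-\E[N\mid\cI]=2N-MN=\lim_{k\to\infty}\frac1k\sum_{j\leq k}(T_j^{-1}-T_j)\Sigma\chi_j.$$
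The $L^p$ norm of this function is at most $2\|J\mathbf 1\|_p$. For integers $p\geq2$ we have $\E|J\mathbf 1|^p\leq\E N^{p-2}|J\mathbf 1|^2=\E N^{p-1}$. By induction all moments are finite.

Suppose the second assertion fails, and let $p\geq3$ be the least size of a set for which it fails. Choose $k$, $\varepsilon>0$, and $w^1,\ldots,w^p$ supported in $\{1,\ldots,k\}$, such that with positive probability there are distinct particles $Z^l$ in $\Pi_{w^l}$ with $|\kappa(\{Z^1,\ldots,Z^p\})|>\varepsilon$. For $q<p$ consider tuples $\tau=(Z^1,\ldots,Z^q)$ of distinct particles with $Z^l$ in $\Pi_{w^l}$. The measure $\E\sum_\tau$ is finite, and is preserved by $U_j$ for $j>k$.

We use the following observation. Suppose that to each $\tau$ we attach boundedly many finite sets of particles, its \emph{mates}, in a way that commutes with permutations and with the $T_j$. Then, almost surely, a mate whose entries beyond $k$ lie in $\{0,1\}$ agrees with $\tau$ at every $j>k$ at which $\tau$ is constant. Indeed, let $a$ be the measure of the tuples for which this fails at $j$. It does not depend on $j$. Applying $U_j$ gives a set of tuples of measure $a$ having a mate for which $j$ is the only index beyond $k$ with an entry outside $\{0,1\}$. Different $j$ require different mates. So $\sum_ja<\infty$, and $a=0$.

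First take $q=p-1$, and let the mates be the particles $Z\notin\tau$ with $|\kappa(\tau\cup\{Z\})|>\varepsilon$. The sign sequences of distinct particles are orthonormal in the mean, so by Bessel's inequality there are at most $\varepsilon^{-2}$ mates. Hence the columns $(0,\ldots,0,1)$ and $(1,\ldots,1,0)$ do not occur in $(Z^1,\ldots,Z^p)$ beyond $k$. By the minimality of $p$, their frequencies are $2^{-p}(1-\kappa)$ and $2^{-p}(1+(-1)^{p-1}\kappa)$. So $\kappa=1$ and $p$ is even.

Now take $q=p-2$, and let the mates be the pairs disjoint from $\tau$ whose union with $\tau$ has $\kappa=1$. Two different mates would have a symmetric difference of size two or four with $\kappa=1$. By Lemma \ref{limit} there is thus at most one mate. So $Z^{p-1}$ agrees with $Z^1,\ldots,Z^{p-2}$ at every large index where these agree. This contradicts the minimality of $p$, by which the columns of $p-1$ particles are uniformly distributed.
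\end{proof}

\begin{lemma}\label{variance}
Let $g$ be bounded, real and stable, and put $u=\Sigma g-\E[\Sigma g\mid\cI]$. Then $Mu=u$ and $\|u\|_2^2=\E\Sigma(g^2)$.
\end{lemma}

\begin{proof}
We have $(T_1-1)u=(T_1+1)Jg$. By Lemma \ref{intertwine}, the functions $(M-1)u$ and $M_cu$ for $c\geq2$ are fixed by $T_1$. They are symmetric and orthogonal to all $\cI$-measurable functions, so they vanish.

By symmetry $2\la T_1^cu,u\ra=\la M_cu,u\ra$. So the spectral measure of $u$ under $T_1$ is $\|u\|_2^2(1+\cos\theta)\,d\theta/2\pi$. Away from $\theta=\pi$, that of $Jg$ is therefore $\|u\|_2^2(1-\cos\theta)\,d\theta/2\pi$. Since $\|Jg\|_2^2=\E\Sigma(g^2)$, it remains to show that the projection $u_\pi$ of $Jg$ onto $\ker(T_1+1)$ is zero.

For $j\geq2$, \eqref{flip} gives $(T_j-1)Jg=(T_j+1)\Sigma(g\chi_1\chi_j)$. If $|c|\geq2$ then $\Pi_0$ and $\Pi_{ce_1}$ share no particle. So by \eqref{orth}, with $j$ in place of $1$, the function $\Sigma(g\chi_1\chi_j)$ is orthogonal to its images under these $T_1^c$. Its spectral measure thus has no atoms. Hence $T_ju_\pi=u_\pi$ for all $j\geq2$, which gives $Mu_\pi=2u_\pi$. But $MJg=Jg$ gives $Mu_\pi=u_\pi$. So $u_\pi=0$.
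\end{proof}

\subsection{Identification of the limit}
Let $\phi$ be a continuous function of position, supported in our ball, with $0\leq\phi\leq1/2$. For $0\leq s\leq1$ put
$$G_s=\prod_{Z\in\Pi_0}(1-s\phi(Z)),\qquad G^\pm=\prod_{Z\in\Pi_0}\big(1-s\phi(Z)\pm s\phi(Z)\chi_1(Z)\big).$$
The product $G^+$ involves only the particles with $Z_1=1$, and $G^-$ only those with $Z_1=0$. Hence $T_1G^+=G^-$. Expanding the products gives an orthogonal series
$$G^\pm=G_s+\sum_{p\geq1}(\pm1)^pJg_p,\qquad g_p\in\mathcal{H}_p,\qquad g_1(Z)=s\phi(Z)\prod_{Z'\neq Z}(1-s\phi(Z')).$$

Let $\mathcal{P}$ be the orthogonal projection onto $\ker(M-1)$. By Lemmas \ref{intertwine} and \ref{indep}, $\mathcal{P}Jg_p=0$ for $p\geq2$, and $\mathcal{P}Jg_1=J\bar g$, where $\bar g$ is the projection of $g_1$ onto the stable functions. This projection is a conditional expectation, so $\bar g$ is bounded. Applying $\mathcal{P}$ to $T_1G^+=G^-$ and using \eqref{flip}, we find
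$$(T_1-1)\mathcal{P}G_s=-(T_1+1)J\bar g=-(T_1-1)\Sigma\bar g.$$
So $\mathcal{P}G_s+\Sigma\bar g$ is $\cI$-measurable.

Let $a(x)$ be bounded. The function $g=a(x)\phi$ is stable, and we let $u$ be as in Lemma \ref{variance}. That lemma and its polarised form give
$$\la G_s,u\ra=\la\mathcal{P}G_s,u\ra=-\la\Sigma\bar g,u\ra=-\E\Sigma(\bar gg)=-\E\Sigma(g_1g).$$
By Lemma \ref{limit}(2), this can be rewritten as
$$\E\Big[a(x)\sum_{Z\in\Pi_0}\phi(Z)\prod_{Z'\neq Z}(1-s\phi(Z'))\Big]=\E\big[a(x)f(x)G_s\big]\int\phi.$$
The sum on the left is $-\partial_sG_s$. Hence $\E[a(x)e^{sf(x)\int\phi}G_s]$ is constant in $s$ for every bounded $a$. Comparing $s=0$ with $s=1$ gives
$$\E\Big[\prod_{Z\in\Pi_0}(1-\phi(Z))\ \Big|\ x\Big]=\exp\Big(-f(x)\int\phi\Big).$$
This is the generating functional of the Poisson process with intensity $f(x)$, and by analyticity its values for $\phi\leq1/2$ determine the law. The ball and the bound on $f(x)$ were arbitrary. Every subsequential limit therefore has the stated law, which proves Theorem \ref{poisson}. \qed

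\begin{remark}\label{gaps}
Let $d=1$ and let $F$ be the distribution function of $\mu$. Benjamini and Solomyak \cite{BS} consider the gaps $\gamma_i$ between consecutive points of $2^nF(\Sigma_n)$. Take $x$ with law $\mu$ in Theorem \ref{poisson}. Since $F'=f$ almost everywhere, these points, seen from the uniformly distributed point $2^nF(x)$, converge to a Poisson process of intensity one. Considering the probability that an interval of length $s$ is empty gives $2^{-n}\sum_i\max(\gamma_i-s,0)\to e^{-s}$. Differentiating these convex functions, we see that the proportion of gaps exceeding $s$ tends to $e^{-s}$.
\end{remark}

\begin{remark}
The proof of Proposition \ref{typical} varies every eigenvalue independently. It therefore gives no explicit approximation regular parameter, and it does not cover thinner families such as the scalar matrices in dimension $d\geq2$. The restriction to two digits in Theorem \ref{poisson} is used in Lemmas \ref{limit} and \ref{indep}. We expect that theorem to hold for all digit sets, but we have not proved this.
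\end{remark}

\end{document}
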